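\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\nnorm}[1]{|\!|\!| #1|\!|\!|}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Av}{Av}

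\begin{document}

\title{Families of $k$ polynomials have complexity at most $k-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Host--Kra factor of order $k-1$ is characteristic for
the multiple ergodic averages along any $k\geq 2$ essentially distinct
integer polynomials, whatever their degrees. This solves a problem of
Bergelson, Leibman and Lesigne and of Frantzikinakis. We also give a
formula for the smallest characteristic order, and use it to disprove the
conjecture that this order can be computed on Weyl systems. On the
combinatorial side, we deduce that the Gowers norm $U^k$ controls every
polynomial progression of length $k+1$ modulo a large prime.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

The polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{BL}
leads to the study of the averages
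\begin{equation}\label{E:av}
 \frac1N\sum_{n=1}^N T^{p_1(n)}f_1\cdots T^{p_k(n)}f_k ,
\end{equation}
where $(X,\mu,T)$ is an invertible measure preserving system on a Lebesgue
probability space and $f_j\in L^\infty(\mu)$. Constant terms can be
absorbed into the functions. So by a \emph{family} we mean a set
$P=\{p_1,\ldots,p_k\}$ of distinct nonzero polynomials in $\Z[n]$ that
vanish at $0$, and we always put $p_0=0$.

Let $\cZ_s$ be the Host--Kra factor of order $s$ of an ergodic system. By
\cite{HK1} it is an inverse limit of ergodic $s$-step nilsystems, and
$\E(f|\cZ_s)=0$ if and only if the seminorm $\nnorm{f}_{s+1}$ vanishes.
The factor $\cZ_s$ is \emph{characteristic} for $P$ if the averages
\eqref{E:av} tend to $0$ in $L^2(\mu)$ whenever $\E(f_j|\cZ_s)=0$ for some
$j$.

\begin{theorem}[{\bf Host--Kra \cite{HK2}, Leibman \cite{L3}}]\label{T:HKL}
For every family $P$ the averages \eqref{E:av} converge in $L^2(\mu)$, and
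there is an $s$ such that $\cZ_s$ is characteristic for $P$ in every
ergodic system.
\end{theorem}

The value of $s$ supplied by the proof grows rapidly with the degrees of
the polynomials. One would like to know the best value.

\begin{definition}
The \emph{complexity} $c(P)$ is the least $s\geq1$ such that $\cZ_s$ is
characteristic for $P$ in every ergodic system. The \emph{Weyl complexity}
$w(P)$ is defined in the same way using only \emph{Weyl systems}, that is,
ergodic unipotent affine maps of compact abelian Lie groups.
\end{definition}

Up to normalization, these notions are due to Bergelson, Leibman and
Lesigne \cite{BLL}. For $P=\{n,2n,\ldots,kn\}$, $k\geq 2$, both numbers
equal $k-1$ \cite{HK1,Z}. The next two questions go back to \cite{BLL}. The
first is on Frantzikinakis's list of open problems \cite{F2}, and positive
answers to both are conjectured in \cite{K2}.

\begin{question}\label{Q:1}
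Is $c(P)\leq k-1$ for every family of $k\geq2$ polynomials?
\end{question}

\begin{question}\label{Q:2}
Is $c(P)=w(P)$ for every family?
\end{question}

The answers are positive for linearly independent polynomials \cite{FK},
for $k\leq 3$ \cite{F1}, and for the homogeneous progressions of Kuca
\cite{K2}. Leibman \cite{L4} described the relevant orbit closures
explicitly for several classes of nilsystems. As far as we know, both
questions have remained open in general. We answer the first positively
and the second negatively.

\begin{bigthm}\label{T:A}
Every family $P$ of $k\geq2$ polynomials satisfies $c(P)\leq k-1$.
\end{bigthm}

\begin{bigthm}\label{T:B}
The family
$$
 P_*=\{n,\ 2n,\ 3n,\ 4n,\ n^3+2n,\ n^3+2n^2,\ n^3-2n^2\}
$$
has $w(P_*)=3$ and $c(P_*)\geq4$.
\end{bigthm}

Both results rest on a formula for the complexity. For
$y=(y_1,\ldots,y_r)$ we write $p_j(y)=(p_j(y_1),\ldots,p_j(y_r))$.

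\begin{definition}
An \emph{$r$-fold relation} for $P$ is a tuple of polynomials
$Q_0,\ldots,Q_k\in\Q[u_1,\ldots,u_r]$ such that
\begin{equation}\label{E:rel}
 \sum_{j=0}^k Q_j\big(x+p_j(y)\big)=0\qquad\text{for all }x,y\in\Z^r.
\end{equation}
Its \emph{degree} is the largest total degree of a $Q_j$. We let $d_r(P)$
be the least $s\geq 1$ that bounds the degrees of all $r$-fold relations,
and we set $d(P)=\sup_r d_r(P)$.
\end{definition}

\begin{bigthm}\label{T:C}
For every family $P$ we have $c(P)=d(P)$ and $w(P)=d_1(P)$. Moreover,
$c(P)\leq w(P)^2$.
\end{bigthm}

The formula for $w(P)$ is known \cite{BLL,K2}; our argument reproves it
along the way. We shall see that only $r\leq w(P)$ matters, so that $c(P)$
can be found by finite linear algebra.

For the lower bound on $w(P)$ we use the method by which Frantzikinakis, Lesigne and
Wierdl \cite{FLW} separated $k$-recurrence from $(k+1)$-recurrence. They
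solve a Vandermonde system to get a polynomial identity along a
progression, and they turn the identity into a dynamical obstruction by
evaluating it on the orbits of a skew product. The degree that can be
reached in this way is dictated by the number of terms. In
Section~\ref{S:bad} we also construct a noncommutative system,
on which identities in several variables can be evaluated. In
Section~\ref{S:good} we bound the degree of these identities by a
confluent Vandermonde argument, and we prove that there are no other
obstructions. Section~\ref{S:comb} carries the upper bounds over to
$\Z/N\Z$.

\section{Bad factors for polynomial averages}\label{S:bad}

Throughout, $G$ is a connected, simply connected nilpotent Lie group with
Lie algebra $\fg$, $\Gamma$ is a lattice in $G$, and $\fg_\Q$ is the
rational span of $\log\Gamma$. A subalgebra $\fh$ is \emph{rational} if it
is spanned by elements of $\fg_\Q$. In that case $H=\exp\fh$ meets $\Gamma$
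in a lattice, and $H\Gamma/\Gamma$ is a closed subnilmanifold. Integrals
over nilmanifolds are taken with respect to Haar probability measure, and
$e(t)=e^{2\pi it}$. A map $g\colon\Z^l\to G$ is a \emph{polynomial} of
degree $D$ if $\log g$ is one. A \emph{horizontal character} is a
continuous homomorphism $\chi\colon G\to\R$ with $\chi(\Gamma)\subset\Z$.

\begin{theorem}[{\bf Leibman, Green--Tao}]\label{T:equi}
Let $F\in C(G/\Gamma)$ and $l,D\in\N$. For every polynomial
$g\colon\Z^l\to G$, the averages of $F(g(n)\Gamma)$ along all F\o lner
sequences have a common limit $\Av_n F(g(n)\Gamma)$. For every $\eta>0$
there is a finite set $\Xi$ of nonzero horizontal characters such that
$$
 \Big|\Av_n F(g(n)\Gamma)-\int F\Big|\leq\eta
$$
whenever $\deg g\leq D$ and no $\chi\circ g$ with $\chi\in\Xi$ is constant
modulo $1$.
\end{theorem}

The first assertion is from \cite{L2}. The second is
\cite[Theorem~8.6]{GT}, applied to cubes whose side tends to infinity.
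Since all F\o lner sequences are allowed, iterated Ces\`aro limits are also
equal to $\Av$.

We need two more facts from \cite{L1}. First, every nilsystem embeds in a
translation on some $G/\Gamma$ as above. Second, for every polynomial
$g\colon\Z\to G$ there are an ergodic nilsystem $(X,T)$, a point
$x_0\in X$ and a continuous map $\pi\colon X\to G/\Gamma$ with
$\pi(T^mx_0)=g(m)\Gamma$. Ergodic nilsystems, and in particular Weyl
systems, are uniquely ergodic. So for continuous $f_0,\ldots,f_k$ and
every point $x$ of such a system,
\begin{equation}\label{E:Lambda}
 \Lambda(f_0,\ldots,f_k):=\lim_{N\to\infty}\frac1N\sum_{n=1}^N
 \int\prod_{j=0}^kT^{p_j(n)}f_j\,d\mu
 =\Av_{m,n}\prod_{j=0}^kf_j\big(T^{m+p_j(n)}x\big).
\end{equation}

We call a polynomial $g\colon\Z\to G$ \emph{pure} if
\begin{equation}\label{E:pure}
 g(m)=\exp\Big(\sum_a\beta_a\,\xi_a(m)\Big),
\end{equation}
where the sum is finite, the $\xi_a$ are polynomials with coefficients in
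$\fg_\Q$ and no constant term, and the real numbers $\beta_a$ together with
$1$ are linearly independent over $\Q$. The orbit closures of pure
polynomials are easy to compute.

\begin{lemma}\label{L:orbit}
Let $g$ be pure, and let $L_j\colon\Z^l\to\Z$, $j\in J$, be finitely many
integer polynomials that vanish at $0$. Let $\fh\subset\fg^J$ be the real
Lie algebra generated by the vectors $\big(\xi_a(L_j(n))\big)_{j\in J}$,
for all $a$ and all $n\in\Z^l$, and let $H=\exp\fh$. Then for every
$q\in\N$ the sequence $\big(g(L_j(n))\Gamma\big)_{j\in J}$, restricted to
any coset of $q\Z^l$, is equidistributed in $H\Gamma^J/\Gamma^J$.
\end{lemma}

\begin{proof}
The algebra $\fh$ is rational, and $\tilde g(n)=(g(L_j(n)))_j$ lies in $H$.
Let $\chi$ be a nonzero horizontal character of $H$. Its differential is
rational and vanishes on $[\fh,\fh]$, so it is nonzero on some generator.
Hence $\chi\circ\tilde g=\sum_a\beta_aR_a$, where the $R_a$ are rational
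polynomials that vanish at $0$ and are not all zero. Some $R_a(qn+n_0)$ is
then nonconstant. It follows that $\chi(\tilde g(qn+n_0))$ has a
nonconstant term whose coefficient is a nontrivial rational combination of
the $\beta_a$, and so it is not constant modulo $1$. Now apply
Theorem~\ref{T:equi}.
\end{proof}

An $r$-fold relation is \emph{full} if every $Q_j$ is divisible by
$u_1\cdots u_r$.

\begin{lemma}\label{L:full}
Let $(Q_j)$ be an $r$-fold relation and
$\varnothing\neq S\subset\{1,\ldots,r\}$. Keep in each $Q_j$ only the
monomials whose set of variables is exactly $\{u_a\colon a\in S\}$. The
result is a full $|S|$-fold relation.
\end{lemma}

\begin{proof}
Taking $x_a=y_a=0$ in \eqref{E:rel} shows that the substitution $u_a=0$
maps relations to relations. The lemma follows by inclusion and exclusion.
\end{proof}

The next result turns relations into systems. Part (i) of the proof is the
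construction of \cite{FLW}.

\begin{proposition}\label{P:lower}
We have $w(P)\geq d_1(P)$ and $c(P)\geq d(P)$.
\end{proposition}

\begin{proof}
Let $(Q_j)$ be an $r$-fold relation of degree $D\geq2$. By
Lemma~\ref{L:full} we may assume that it is full, and we clear
denominators. Taking $y=0$ gives $\sum_jQ_j=0$, so $\deg Q_{j_0}=D$ for
some $j_0\geq1$. It suffices to find an ergodic system, which must be a
Weyl system if $r=1$, and functions such that
$\Lambda(f_0,\ldots,f_k)\neq0$ and $\nnorm{f_{j_0}}_D=0$. Indeed,
$\cZ_{D-1}$ is then not characteristic.

(i) Let $r=1$. Fix an irrational $\alpha$, and let $R$ be the ergodic
affine map of $\mathbb T^D$ with $R^m(0)=(m\alpha,\ldots,m^D\alpha)$. Let
$f_j$ be the character with $f_j(R^m0)=e(\alpha Q_j(m))$. By \eqref{E:rel}
and \eqref{E:Lambda} we have $\Lambda(f_0,\ldots,f_k)=1$. If $b$ is the
leading coefficient of $Q_{j_0}$, then
$\nnorm{f_{j_0}}_D^{2^D}=\Av_h e(\pm D!\,b\,\alpha h_1\cdots h_D)=0$.

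(ii) For general $r$, consider the nilpotent associative algebra
$$
 \cA=\bigoplus_{1\leq a\leq b\leq r}\cA_{a,b},\qquad
 \cA_{a,b}=(\R^D)^{\otimes(b-a+1)} .
$$
The product $\cA_{a,b}\times\cA_{b+1,b'}\to\cA_{a,b'}$ is the tensor
product, and all other products are zero. Let $G=1+\cA$, whose Lie algebra
is $\cA$, and let $\Gamma$ consist of the elements with integer
coordinates. The subgroup $1+\cA_{1,r}$ is central. Put
$v(u)=(u,u^2,\ldots,u^D)$, and let $\xi_a(u)$ be the copy of $v(u)$ in
$\cA_{a,a}$. Choose $\beta_1,\ldots,\beta_r$ so that \eqref{E:pure} defines
a pure polynomial $g$. For $u\in\Z^r$ write
$V(u)=v(u_1)\otimes\cdots\otimes v(u_r)$. Since the relation is full, there
are integer linear forms $\lambda_j$ on $\cA_{1,r}$ with
$\lambda_j(V(u))=Q_j(u)$.

Take any polynomials $L_j$ as in Lemma~\ref{L:orbit}. The algebra $\fh$
lies in the associative algebra generated by its generators, and that
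algebra is graded by the pairs $(a,b)$. On the other hand, if $X_a$ is a
generator built from $\xi_a$, then
$[X_1,[X_2,\ldots,X_r]\ldots]=X_1X_2\cdots X_r$. Therefore
\begin{equation}\label{E:top}
 \fh\cap\cA_{1,r}^J=\operatorname{span}\Big\{
 \big(V(L_j(n_1),\ldots,L_j(n_r))\big)_{j\in J}\colon
 n_1,\ldots,n_r\in\Z^l\Big\}.
\end{equation}

We first use this with $L_j(m,n)=m+p_j(n)$, $0\leq j\leq k$. Let
$Y\subset(G/\Gamma)^{k+1}$ be the subnilmanifold given by
Lemma~\ref{L:orbit}. By \eqref{E:top} and \eqref{E:rel}, the form
$\lambda(Z_0,\ldots,Z_k)=\sum_j\lambda_j(Z_j)$ vanishes on
$\fh\cap\cA_{1,r}^{k+1}$. Let $K$ be the quotient of $\cA_{1,r}^{k+1}$ by
its integer points. This torus acts on $(G/\Gamma)^{k+1}$ by central
translations, so each translate of $Y$ is equal to $Y$ or disjoint from it.
The stabilizer of $Y$ in $K$ is a closed subgroup whose Lie algebra lies in
$\fh$. After multiplying all the $Q_j$ by the number of its components, we
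may assume that the character $e(\lambda)$ of $K$ is trivial on it.

The formula $\Phi(zy)=e(\lambda(z))$, for $z\in K$ and $y\in Y$, now
defines a continuous function on $KY$. Approximate it within $1/2$ by a
finite sum of continuous functions of the form
$F_0\otimes\cdots\otimes F_k$. Averaging the translates over $K$ against
$e(-\lambda)$ does not change $\Phi$, so we may assume that in each term
\begin{equation}\label{E:vert}
 F_j\big((1+Z)y\big)=e(\lambda_j(Z))\,F_j(y)
 \qquad(Z\in\cA_{1,r},\ y\in G/\Gamma).
\end{equation}
As $\Phi=1$ on $Y$, one of the terms has nonzero integral over $Y$. Fix
this term, take $(X,T)$, $x_0$ and $\pi$ with $\pi(T^mx_0)=g(m)\Gamma$, and
put $f_j=F_j\circ\pi$. By \eqref{E:Lambda} and Lemma~\ref{L:orbit},
$$
 \Lambda(f_0,\ldots,f_k)=\int_YF_0\otimes\cdots\otimes F_k\neq0 .
$$

Next we use the forms $L_\omega(m,h)=m+\omega\cdot h$, where
$\omega\in\{0,1\}^D$. Let $Y'$ be the corresponding subnilmanifold and let
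$\mathcal C$ denote complex conjugation. By unique ergodicity and
Lemma~\ref{L:orbit},
$$
 \nnorm{f_{j_0}}_D^{2^D}
 =\Av_{m,h}\prod_\omega\mathcal C^{|\omega|}
 F_{j_0}\big(g(m+\omega\cdot h)\Gamma\big)
 =\int_{Y'}\bigotimes_\omega\mathcal C^{|\omega|}F_{j_0}.
$$
Translating by the elements of \eqref{E:top} and using \eqref{E:vert}, we
see that the last integral is unchanged when multiplied by
$$
 e\Big(t\sum_\omega(-1)^{|\omega|}
 Q_{j_0}(x+\omega_1h_1+\cdots+\omega_Dh_D)\Big),
$$
for any $t\in\R$ and $x,h_1,\ldots,h_D\in\Z^r$. Since $Q_{j_0}$ has degree
$D$, one of its $D$-th differences is nonzero. So the integral is $0$.
\end{proof}

\begin{remark}
The system in (ii) can be taken totally ergodic. For a suitable $q$ the
orbit closure of $x_0$ under $T^q$ is connected, and the proof applies to
$g(qm)$ because $v(qu)$ is obtained from $v(u)$ by rescaling the
coordinates by integers.
\end{remark}

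\begin{corollary}\label{C:example}
The family of Theorem~\ref{T:B} satisfies $c(P_*)\geq4$.
\end{corollary}

\begin{proof}
Let $Q(u)=u_1u_2(u_1-u_2)^2$. This is a quartic form, so for
$x,y\in\Z^2$,
$$
 \sum_{j=0}^4(-1)^j\binom4jQ(x+jy)=24\,Q(y).
$$
Write $\langle p\rangle=(x_1+p(y_1))(x_2+p(y_2))$. Expanding gives
\begin{multline*}
 \langle n^3+2n^2\rangle+\langle n^3-2n^2\rangle-2\langle n^3+2n\rangle
 +2\langle 2n\rangle-2\langle 0\rangle\\
 =8y_1^2y_2^2-4y_1^3y_2-4y_1y_2^3=-4\,Q(y).
\end{multline*}
The first identity plus six times the second is a $2$-fold relation of
degree $4$.
\end{proof}

\section{Good factors for polynomial averages}\label{S:good}

We begin by bounding the degree of a relation. Write $\ord$ for the order
of vanishing of a power series at $0$. The confluent form of the
Vandermonde argument says that if the numbers $b$ are distinct and the
$\psi_b$ are nonzero polynomials, then
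\begin{equation}\label{E:vdm}
 \ord\sum_b\psi_b(z)e^{bz}\leq\sum_b(\deg\psi_b+1)-1 .
\end{equation}
Indeed, the sum is a nonzero solution of a linear differential equation
with constant coefficients and of order $\sum_b(\deg\psi_b+1)$. We need a
version in which the frequencies are polynomials in $y$ and the
coefficients are arbitrary power series that do not depend on $y$.

\begin{lemma}\label{L:order}
Let $J$ be finite and nonempty. For $j\in J$, let the $p_j\in\Q[y]$ be
distinct and vanish at $0$, and let $a_j\in\Q[[t]]$ be nonzero. Put
$o=\min_j\ord a_j$. Then
$$
 F=\sum_{j\in J}a_j(t)\,e^{p_j(y)t}\in\Q[y][[t]]
$$
is not divisible by $t^{|J|+o}$.
\end{lemma}

\begin{proof}
Call a rational number $\delta>0$ \emph{admissible} if
$\deg p_j\leq\delta$ for all $j$. Give the monomial $y^it^n$ the weight
$\delta n-i$. All monomials of $F$ then have nonnegative weight. For a
nonzero series with this property, let $\nu$ be the least weight that
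occurs, write the terms of weight $\nu$ as $\sum_nc_ny^{\delta n-\nu}t^n$,
and call $\phi_\delta(z)=\sum_nc_nz^n$ the \emph{initial series}. We use
three observations.
\begin{enumerate}
\item[(a)] If $\deg p\leq\delta$, then multiplication by $e^{p(y)t}$
preserves $\nu$ and multiplies $\phi_\delta$ by $e^{bz}$, where $b$ is the
coefficient of $y^\delta$ in $p$.
\item[(b)] We have $\delta o\leq\nu\leq\delta\ord\phi_\delta$. The first
inequality holds for each summand of $F$. The second holds because the
exponents of $y$ are nonnegative.
\item[(c)] If $\delta'<\delta$ are admissible, then $\phi_\delta$ is a
polynomial of degree at most $n'=\ord\phi_{\delta'}$. Indeed, passing from
$\delta'$ to $\delta$ adds $(\delta-\delta')n$ to the weight of $y^it^n$.
So every term with $n>n'$ becomes strictly heavier than the term of least
$\delta'$-weight with $n=n'$.
\end{enumerate}

We prove by induction on $|J|$ that $F\neq0$ and that
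\begin{equation}\label{E:ind}
 \ord\phi_\delta\leq|J|+o-1\quad\text{for every admissible }\delta .
\end{equation}
This implies the lemma. If $|J|=1$, then $\ord\phi_\delta=o$.

Let $|J|\geq2$. By (a) we may subtract one of the $p_j$ from all of them,
and so assume that one of them is zero. By (c) we may then assume that
$\delta=\max_j\deg p_j\geq1$. Split $J$ into classes $J_b$ according to the
coefficient $b$ of $y^\delta$ in $p_j$. There are at least two classes.
Choose a polynomial $q_b$ from each class and write
$$
 F=\sum_be^{q_b(y)t}F_b,\qquad
 F_b=\sum_{j\in J_b}a_j(t)\,e^{(p_j(y)-q_b(y))t}.
$$
Let $o_b=\min_{j\in J_b}\ord a_j$. The number $\delta-\frac12$ is
admissible for $F_b$. By the induction hypothesis and (c), $F_b$ is nonzero
and its initial series for the weight given by $\delta$ is a polynomial
$\psi_b$. If $\nu_b$ is the least weight in $F_b$, then using (b) we get
\begin{equation}\label{E:chain}
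 o_b\leq\nu_b/\delta\leq\ord\psi_b\leq\deg\psi_b\leq|J_b|+o_b-1 .
\end{equation}

Let $\nu=\min_b\nu_b$, $I=\{b\colon\nu_b=\nu\}$ and
$\kappa=\lceil\nu/\delta\rceil$. The series
$\sum_{b\in I}\psi_b(z)e^{bz}$ is nonzero. Hence $F\neq0$, and by (a) this
series is $\phi_\delta$. By \eqref{E:chain} we have
$\kappa\leq\ord\psi_b$ for all $b$, and $o_b\leq\kappa$ for $b\in I$.
Applying \eqref{E:vdm} to $z^{-\kappa}\phi_\delta$ gives
$$
 \ord\phi_\delta\leq\kappa-1+\sum_{b\in I}\big(|J_b|+o_b-\kappa\big),
$$
and each term of the sum is at most $|J_b|$. Choose $b_0$ with
$o_{b_0}=o$. If $b_0\in I$, then $\kappa$ and the term of $b_0$ add up to
$|J_{b_0}|+o$. If $b_0\notin I$, then $\kappa\leq|J_{b_0}|+o-1$ by
\eqref{E:chain}. In both cases \eqref{E:ind} follows.
\end{proof}

We write $[u^i]Q$ for the coefficient of $u^i=u_1^{i_1}\cdots u_r^{i_r}$ in
$Q$, and $|i|=i_1+\cdots+i_r$. The absence of relations will be used in the
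following dual form.

\begin{lemma}\label{L:dual}
Let $j\in J\subset\{0,\ldots,k\}$ and $M\in\N$. Suppose that $[u^i]Q_j=0$
for every $r$-fold relation in which $Q_{j'}=0$ for all $j'\notin J$. Then
there is a finitely supported $\rho\colon\Z^r\times\Z^r\to\Q$ such that
every polynomial $Q$ of degree at most $M$ satisfies
$$
 \sum_{x,y}\rho(x,y)\,Q\big(x+p_{j'}(y)\big)=
 \begin{cases}[u^i]Q&\text{if }j'=j,\\
 0&\text{if }j'\in J\setminus\{j\}.\end{cases}
$$
\end{lemma}

\begin{proof}
Consider the finite dimensional space of tuples $(Q_{j'})_{j'\in J}$ of
rational polynomials of degree at most $M$. The functional $[u^i]Q_j$
vanishes on the common kernel of the functionals
$\sum_{j'}Q_{j'}(x+p_{j'}(y))$. So it is a linear combination of them.
\end{proof}

\begin{proposition}\label{P:degree}
Every relation for a family of $k$ polynomials has degree at most $k-1$.
\end{proposition}

\begin{proof}
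First take a nonzero $1$-fold relation of degree $D$, and let
$J=\{j\colon Q_j\neq0\}$. Put
$a_j(t)=\sum_{i}i!\,([u^i]Q_j)\,t^{D-i}$. Then $\min_j\ord a_j=0$, and
$Q_j(u)$ is the coefficient of $t^D$ in $a_j(t)e^{ut}$. With $F$ as in
Lemma~\ref{L:order}, the relation says that the coefficient of $t^D$ in
$e^{xt}F$ vanishes for all $x$. Thus $t^{D+1}$ divides $F$, and the lemma
gives
\begin{equation}\label{E:one}
 D\leq|J|-2 .
\end{equation}

Now let $(Q_j)$ be an $r$-fold relation. Fix $j$ and a multi-index $i$ with
$|i|\geq k$. Partition $\{0,\ldots,k\}\setminus\{j\}$ into possibly empty
sets $S_1,\ldots,S_r$ with $|S_a|\leq i_a$. By \eqref{E:one}, a nonzero
$1$-fold relation supported on $S_a\cup\{j\}$ has degree less than $i_a$.
So Lemma~\ref{L:dual}, in one variable and with $M$ large, gives a weight
$\rho_a$ that extracts the coefficient of $u^{i_a}$ at the index $j$ and
annihilates the indices in $S_a$. Sum \eqref{E:rel} against
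$\prod_a\rho_a(x_a,y_a)$. Every term other than the $j$-th is annihilated
by one of the factors, and what remains is $[u^i]Q_j=0$.
\end{proof}

\begin{remark}
The bound \eqref{E:one} fails for Laurent polynomials, as does observation
(b). If $p=y+y^{-1}$ and $q=y-y^{-1}$, then
$$
 (x+p)^3+(x-p)^3-(x+q)^3-(x-q)^3=12(x+p)+12(x-p)
$$
is a relation of degree $3$ among four terms.
\end{remark}

We turn to the proof that relations are the only obstructions. A
\emph{nilsequence of order $s$} is a sequence $F(g(m)\Gamma)$ with $F$
continuous and $\log g(m)=\sum_{i=1}^sm^iX_i$. Here we require that
$X_i\in\fg_i$ for some rational subalgebras
$\fg=\fg_1\supset\fg_2\supset\cdots$ with
$[\fg_i,\fg_{i'}]\subset\fg_{i+i'}$ and $\fg_{s+1}=0$. We use the following
Wiener--Wintner theorem.

\begin{theorem}[{\bf Host--Kra \cite{HK3}, Eisner--Zorin-Kranich
\cite{EZ}}]\label{T:WW}
Let $(X,\mu,T)$ be ergodic and let $f\in L^\infty(\mu)$ satisfy
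$\E(f|\cZ_s)=0$. Then for almost every $x$ we have
$\frac1M\sum_{m=1}^Mf(T^mx)\overline{\psi(m)}\to0$ for all nilsequences
$\psi$ of order $s$.
\end{theorem}

The first step of the next proof is in the spirit of the factorization
theorem of Green and Tao \cite{GT} and of its Lie algebra variant due to
Altman \cite{A}.

\begin{proposition}\label{P:nil}
Let $g\colon\Z\to G$ be a polynomial with $g(0)=1$. Let
$F_0,\ldots,F_k\in C(G/\Gamma)$ be bounded by $1$, and put
$\varphi_j(m)=F_j(g(m)\Gamma)$. Suppose that $s\geq d(P)$, or that $G$ is
abelian and $s\geq d_1(P)$. Then for each $j\in\{0,\ldots,k\}$ there is a
nilsequence $\psi$ of order $s$ such that
\begin{equation}\label{E:psi}
 \Big|\Av_{m,n}\prod_{j'=0}^k\varphi_{j'}\big(m+p_{j'}(n)\big)\Big|^2
 \leq\Av_m|\psi(m)|^2=\Av_m\varphi_j(m)\overline{\psi(m)} .
\end{equation}
\end{proposition}

\begin{proof}
(i) \emph{Reduction to a pure polynomial.} Write $\R=W\oplus\Q$ as vector
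spaces over $\Q$. We claim that $g=\exp(A)\exp(B)$, where $A$ and $B$ are
polynomials with no constant term and with coefficients in
$W\otimes_\Q\fg_\Q$ and $\fg_\Q$ respectively. Start from $A=B=0$. Suppose
that the error $\log g-\log(\exp A\exp B)$ has its coefficients in some
term of the lower central series. Split the error according to
$\R=W\oplus\Q$, and add the two parts to $A$ and $B$. By the
Baker--Campbell--Hausdorff formula, the new error has its coefficients in
the next term. The claim follows after finitely many steps.

Expanding in a basis of $W$, we see that $g'=\exp A$ is pure; we write it
as in \eqref{E:pure}. Let $\gamma=\exp B$, and choose a basis of $\fg_\Q$
whose integer span lies in $\log\Gamma$. In this basis
$\log(\gamma(m)^{-1}\gamma(m+q))$ is a rational polynomial in $(m,q)$ that
vanishes for $q=0$. If $q$ is a common denominator of its coefficients,
then $\gamma(m)\Gamma$ has period $q$.

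Write $\xi_a(u)=\sum_{i\geq1}\xi_{a,i}u^i$. Let $\fg'$ be the Lie algebra
generated by the $\xi_{a,i}$, and let $G'=\exp\fg'$. Rational conjugates of
$\Gamma$ are commensurable with $\Gamma$, so
$$
 \Gamma'=G'\cap\bigcap_{b=0}^{q-1}\gamma(b)\Gamma\gamma(b)^{-1}
$$
is a lattice in $G'$, commensurable with $G'\cap\Gamma$. For $b\in\Z/q\Z$
define $F_{j',b}\in C(G'/\Gamma')$ by
$F_{j',b}(h\Gamma')=F_{j'}(h\gamma(b)\Gamma)$. Then
$\varphi_{j'}(m)=F_{j',m}(g'(m)\Gamma')$.

(ii) \emph{The orbit closure is large.} Let $\fg_t$ be the span of the
brackets
\begin{equation}\label{E:bracket}
 [\xi_{a_1,i_1},[\xi_{a_2,i_2},\ldots,\xi_{a_r,i_r}]\ldots],
 \qquad r\geq1,\quad|i|\geq t .
\end{equation}
These are rational ideals of $\fg'=\fg_1$, and
$[\fg_t,\fg_{t'}]\subset\fg_{t+t'}$ by the Jacobi identity. Let $\fh$ be
the algebra of Lemma~\ref{L:orbit} for $g'$ and the polynomials
$m+p_{j'}(n)$. We claim that $\fh$ contains the copy of $\fg_{s+1}$ in the
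$j$-th coordinate.

Take a bracket \eqref{E:bracket} with $|i|>s$; in the abelian case we may
assume that $r=1$. It is the coefficient of $u^i$ in the vector valued
polynomial
$$
 \Theta(u)=[\xi_{a_1}(u_1),[\xi_{a_2}(u_2),\ldots,\xi_{a_r}(u_r)]\ldots].
$$
For all $x,y\in\Z^r$ the vector $\big(\Theta(x+p_{j'}(y))\big)_{j'}$ is a
bracket of generators of $\fh$. Since $|i|>d_r(P)$, we can apply
Lemma~\ref{L:dual}, with $J=\{0,\ldots,k\}$, to the coordinates of
$\Theta$. It gives a linear combination of these vectors that equals
$[u^i]\Theta$ in the $j$-th coordinate and $0$ in the others. This proves
the claim.

(iii) \emph{Conclusion.} The group $G_{s+1}=\exp\fg_{s+1}$ is rational and
normal in $G'$, so its orbits in $G'/\Gamma'$ are compact. Let $\tilde F_b$
be the average of $F_{j,b}$ over these orbits. It is a continuous function
on $G'/G_{s+1}\Gamma'$, and it is the orthogonal projection of $F_{j,b}$ on
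the $G_{s+1}$-invariant functions. Put
$\psi(m)=\tilde F_m(g'(m)\Gamma')$. Since $\xi_{a,i}\in\fg_i$, this is a
nilsequence of order $s$. (As $s\geq1$, the residue of $m$ can be recorded
by an extra coordinate $m/q\in\R/\Z$.) By Lemma~\ref{L:orbit}, applied to
the single polynomial $m$, both $\Av|\psi|^2$ and
$\Av\varphi_j\overline\psi$ are equal to $\frac1q\sum_b\int|\tilde F_b|^2$.

Restrict $(m,n)$ to a coset of $q\Z^2$, and let $b_{j'}$ be the residue of
$m+p_{j'}(n)$ on it. By Lemma~\ref{L:orbit}, the mean over this coset of
the product in \eqref{E:psi} is the integral of
$\bigotimes_{j'}F_{j',b_{j'}}$ over the subnilmanifold defined by $\fh$. By
(ii), the Haar measure of this subnilmanifold is invariant under $G_{s+1}$
acting in the $j$-th coordinate. So we may replace $F_{j,b_j}$ by
$\tilde F_{b_j}$. The $j$-th marginal is the Haar measure of $G'/\Gamma'$,
and hence the integral has modulus at most $\int|\tilde F_{b_j}|$. As the
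coset varies, $b_j$ is uniformly distributed. The Cauchy--Schwarz
inequality now gives \eqref{E:psi}.
\end{proof}

\begin{corollary}\label{C:upper}
We have $c(P)\leq d(P)$ and $w(P)\leq d_1(P)$.
\end{corollary}

\begin{proof}
Let $s=d(P)$. Since the averages \eqref{E:av} converge in $L^2(\mu)$, it is
enough to prove that
\begin{equation}\label{E:goal}
 |\Lambda(f_0,\ldots,f_k)|\leq\norm{\E(f_j|\cZ_s)}_{L^2(\mu)}
\end{equation}
for functions bounded by $1$ on an ergodic system. By Theorem~\ref{T:HKL},
we change $\Lambda$ by an arbitrarily small amount if we replace all the
functions by their conditional expectations on a suitable factor that is a
nilsystem. This does not increase the right side, because the factor
$\cZ_s$ of the nilsystem is contained in that of $X$. So we may assume that
$X$ is an ergodic nilsystem and, by approximation in $L^2(\mu)$, that the
functions are continuous.

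Let $f=\E(f_j|\cZ_s)$. Choose a point $x$ at which Theorem~\ref{T:WW} holds
for $f_j-f$ and the pointwise ergodic theorem holds for $|f|^2$. Embed $X$
in some $G/\Gamma$, extend the functions, and move the base point to $x$.
The sequences $\varphi_{j'}(m)=f_{j'}(T^mx)$ then have the form required in
Proposition~\ref{P:nil}. The resulting $\psi$ satisfies
$$
 \Av|\psi|^2=\lim_{M\to\infty}\frac1M\sum_{m=1}^Mf(T^mx)\overline{\psi(m)}
 \leq\norm{f}_{L^2(\mu)}\big(\Av|\psi|^2\big)^{1/2}.
$$
Together with \eqref{E:Lambda} and \eqref{E:psi}, this gives
\eqref{E:goal}.

In a Weyl system we have $T^mx=\sum_i\binom miz_i$ for finitely many group
elements $z_i$, and the group embeds in a torus. So we can take $G$ abelian
and run the last paragraph with $s=d_1(P)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:A} and~\ref{T:C}]
The two formulas of Theorem~\ref{T:C} follow from
Proposition~\ref{P:lower} and Corollary~\ref{C:upper}. Theorem~\ref{T:A}
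then follows from Proposition~\ref{P:degree}.

It remains to show that $d(P)\leq d_1(P)^2$. By Lemma~\ref{L:full} it is
enough to consider a full $r$-fold relation. Let $u^i$ be a monomial of top
degree that occurs in it. Fix $a$, set $y_b=0$ for all $b\neq a$, and take
the coefficient of $\prod_{b\neq a}x_b^{i_b}$ in \eqref{E:rel}. We get a
$1$-fold relation of degree at least $i_a$, so $i_a\leq d_1(P)$.

Next, differentiate \eqref{E:rel} $i_a-1$ times in $x_a$ for every $a$.
This gives a relation of degree $r$ in which $u_1\cdots u_r$ occurs. By
Lemma~\ref{L:full} there is a nonzero relation of the form
$(c_ju_1\cdots u_r)_j$. Restricting to the diagonal gives the $1$-fold
relation $(c_ju^r)_j$. So $r\leq d_1(P)$, and $|i|\leq d_1(P)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
In view of Corollary~\ref{C:example} and Theorem~\ref{T:C}, we must show
that $d_1(P_*)=3$. The fourth difference of $u^3$ gives a relation of
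degree $3$. Suppose that there is one of larger degree. Differentiating in
$x$, we may assume that its degree is $4$. The cubic members of $P_*$ are
$$
 z_\tau(y)=y^3+2\tau y^2+2(1-\tau^2)y,\qquad\tau\in\{-1,0,1\},
$$
so the relation can be written as
$$
 \Psi(x,y):=\sum_\tau B_\tau\big(x+z_\tau(y)\big)=\sum_{j=0}^4A_j(x+jy).
$$
The right side shows that $\Psi$ has total degree at most $4$.

Suppose that $\max_\tau\deg B_\tau\geq3$. Differentiate once in $x$ if this
maximum is $4$, and then put $x=0$. We get numbers $c_\tau$, not all zero,
such that $\sum_\tau c_\tau z_\tau^3$ has degree at most $6$. But
$$
 z_\tau^3=y^9+6\tau y^8+6(\tau^2+1)y^7+\cdots,
$$
and the functions $1,\tau,\tau^2+1$ are linearly independent on
$\{-1,0,1\}$. This is a contradiction, so $\deg B_\tau\leq2$ for all
$\tau$.

Now let $b_\tau=[u^2]B_\tau$. Up to terms of total degree at most $3$,
$$
 \Psi=\sum_\tau b_\tau\big(y^6+4\tau y^5+4y^4+2xy^3\big).
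$$
The terms of degree $6$ and $5$ must vanish, so
$\sum_\tau b_\tau=\sum_\tau\tau b_\tau=0$. Hence $\Psi$ has total degree at
most $3$, and $\sum_{j=0}^4([u^4]A_j)(x+jy)^4=0$. By the Vandermonde
determinant, $[u^4]A_j=0$ for all $j$. So the relation does not have degree
$4$, a contradiction.
\end{proof}

\section{Combinatorial consequence}\label{S:comb}

For a prime $N$ and functions $f_j\colon\Z/N\Z\to\mathbb C$, put
$$
 \Lambda_N(f_0,\ldots,f_k)=\frac1{N^2}\sum_{x,y\in\Z/N\Z}\
 \prod_{j=0}^kf_j\big(x+p_j(y)\big).
$$
The true complexity problem asks which Gowers norms control $\Lambda_N$.
Kuca \cite{K1,K2} solved it for several classes of progressions, and his
conjecture in \cite{K2} includes the statement that $U^k$ always suffices.
We now prove this statement, with no effective bound on $\delta$.

\begin{corollary}\label{C:ff}
Let $P$ be a family of $k\geq2$ polynomials and let $s\geq c(P)$; for
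instance, let $s=k-1$. For every $\varepsilon>0$ there is $\delta>0$ with
the following property. If $N$ is a large enough prime, the functions
$f_0,\ldots,f_k$ are bounded by $1$, and
$\min_j\norm{f_j}_{U^{s+1}}\leq\delta$, then
$|\Lambda_N(f_0,\ldots,f_k)|\leq\varepsilon$.
\end{corollary}

We use three known results. In each of them $N$ is a large prime, and the
functions on $\Z/N\Z$ are bounded by $1$ and are viewed as periodic
functions on $\Z$.
\begin{enumerate}
\item[(I)] There are $K\in\N$ and $\theta>0$, depending only on $P$, such
that $|\Lambda_N(f_0,\ldots,f_k)|\leq
\min_j\norm{f_j}_{U^K}^\theta+O(N^{-\theta})$; see \cite{P}.
\item[(II)] Given $K\geq2$ and $\delta>0$, there are finitely many
nilmanifolds and a constant $C$ with the following property. If
$\norm{f}_{U^K}\geq\delta$, then
$|\Av_mf(m)\overline{F(g(m)\Gamma)}|\geq1/C$ on one of these nilmanifolds,
where $F$ has Lipschitz norm at most $C$, $\deg g\leq C$, and $g(m)\Gamma$
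is $N$-periodic. This is the periodic form \cite{M,CS} of the inverse
theorem of Green, Tao and Ziegler \cite{GTZ2}.
\item[(III)] Fix a nilmanifold, a filtration and a continuous function as
in the definition of a nilsequence $\psi$ of order $s$. Then
$\Av f\overline\psi\to0$ as $\norm{f}_{U^{s+1}}\to0$, uniformly in $N$ and
in the polynomial that defines $\psi$; see \cite[Appendix~G]{GTZ1}.
\end{enumerate}
In (II) we may assume that $g(0)=1$, after translating $F$ by an element of
a bounded fundamental domain.

\begin{proof}[Proof of Corollary~\ref{C:ff}]
Suppose that the statement fails. Then there are an index $j$, an infinite
set of primes $N$, and functions $f_{i,N}$ bounded by $1$, such that
$\norm{f_{j,N}}_{U^{s+1}}\to0$ and
$|\Lambda_N(f_{0,N},\ldots,f_{k,N})|>\varepsilon$. Fix a nonprincipal
ultrafilter on this set of primes. Limits in $N$, and the words ``most
$N$'', refer to this ultrafilter. A \emph{nil-array} is a sequence of
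functions $\varphi_N(m)=F(g_N(m)\Gamma)$, where $G/\Gamma$ and the
continuous function $F$ are fixed, and the $g_N$ are polynomials of bounded
degree with $g_N(0)=1$. Finitely many nil-arrays can be realized on one
nilmanifold by taking a product.

(i) \emph{Proposition~\ref{P:nil} holds for nil-arrays.} By this we mean
that \eqref{E:psi} holds in the limit, where the $\psi_N$ are nilsequences
of order $s$ whose nilmanifold, filtration and function do not depend on
$N$.

To see this, let $\Z^*\subset\R^*$ be the ultrapowers of $\Z$ and $\R$, and
write $\R^*=W\oplus\Q\Z^*$ as vector spaces over $\Q$. The factorization in
step (i) of the proof of Proposition~\ref{P:nil} is purely algebraic, and
we carry it out with this splitting. For most $N$ it gives
$$
 g_N(m)=\exp\Big(\sum_a\beta_{a,N}\,\xi_a(m)\Big)\gamma_N(m).
$$
Here the $\xi_a$ do not depend on $N$, the classes $\beta_a$ of the
sequences $(\beta_{a,N})_N$ are linearly independent elements of $W$, and
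the coefficients of $\log\gamma_N$ are rational with bounded denominators.
The sequences $\gamma_N(m)\Gamma$ therefore have a common period $q$ and
take their values in a fixed finite set, so they coincide for most $N$.
Consequently $G'$, $\Gamma'$, $\fh$, the filtration, and the functions
$F_{j',b}$ and $\tilde F_b$ do not depend on $N$.

The rest of that proof uses the numbers $\beta_a$ only through
Lemma~\ref{L:orbit}, and this lemma remains true in the limit. Indeed, for
each nonzero horizontal character, the coefficient found in its proof is
now a nonzero element of $W$. So it does not lie in $\Q\Z^*$. On the other
hand, if a polynomial of degree at most $D$ is constant modulo $1$, then
its nonconstant coefficients lie in $\frac1{D!}\Z$. Hence, for most $N$,
the composition with the character is not constant modulo $1$. This is
enough, because the set $\Xi$ in Theorem~\ref{T:equi} is finite.

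(ii) \emph{Approximation by nil-arrays.} Put
$\langle f,f'\rangle=\lim_N\Av_mf_N(m)\overline{f'_N(m)}$, and let
$\norm{\cdot}$ be the associated seminorm. Let $\mathcal N$ be the vector
space of nil-arrays $\varphi$ such that $\varphi_N$ is $N$-periodic for
most $N$. For $\eta>0$ and each $i$, choose $\varphi_i^\eta\in\mathcal N$
with
$$
 \norm{f_i-\varphi_i^\eta}^2\leq
 \inf_{\varphi\in\mathcal N}\norm{f_i-\varphi}^2+\eta^2 .
$$
Composing with the nearest point map onto the unit disc, we may assume that
the function defining $\varphi_i^\eta$ is bounded by $1$. In the Hilbert
space completion, $\varphi_i^\eta$ lies within $\eta$ of the projection of
$f_i$ on the closure of $\mathcal N$. Thus
$$
 \Vert\varphi_i^\eta-\varphi_i^{\eta'}\Vert\leq\eta+\eta',\qquad
 |\langle f_i-\varphi_i^\eta,\varphi\rangle|\leq\eta\norm{\varphi}
 \quad\text{for }\varphi\in\mathcal N .
$$
By the Arzel\`a--Ascoli theorem, the Lipschitz functions in (II) converge
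uniformly along the ultrafilter. So the second inequality and (II) show
that, for every $K$,
\begin{equation}\label{E:small}
 \lim_{\eta\to0}\,\lim_N\,\Vert f_{i,N}-\varphi_{i,N}^\eta\Vert_{U^K}=0 .
\end{equation}

By (I) and \eqref{E:small} we can fix $\eta<\varepsilon/2$ with
$\lim_N|\Lambda_N(\varphi^\eta_{0,N},\ldots,\varphi^\eta_{k,N})|
\geq\varepsilon/2$. For $N$-periodic functions, $\Lambda_N$ is the mean
over $\Z^2$. Since $s\geq d(P)$ by Theorem~\ref{T:C}, part (i) gives
$\psi=(\psi_N)$ with $\norm{\psi}\geq\varepsilon/2$ and
$$
 \norm{\psi}^2=\langle\varphi_j^\eta,\psi\rangle
 \leq(\eta+\eta')\norm{\psi}+|\langle\varphi_j^{\eta'},\psi\rangle|
$$
for every $\eta'>0$. Let $\eta'\to0$. By \eqref{E:small} and our assumption
on $f_j$, we have
$\lim_N\Vert\varphi_{j,N}^{\eta'}\Vert_{U^{s+1}}\to0$. So the last term
tends to $0$ by (III). We get $\norm{\psi}\leq\eta<\varepsilon/2$, a
contradiction.
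\end{proof}

\end{document}
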